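\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fh}{\mathfrak{h}}

\begin{document}
\title[On measure equivalence of subdirect products]{On measure equivalence of subdirect products of free groups and of limit groups over Droms RAAGs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach to every finitely presented residually Droms RAAG a real nilpotent Lie algebra with a finite family of ideals, and we show that it is a measure equivalence invariant. This leads to the complete measure equivalence classification of finitely presented subgroups of direct products of free and surface groups. Moreover, for every prime $p$ we construct a finitely generated subgroup of a direct product of three free groups such that the indices of its ergodic self-couplings are precisely the integer powers of $p$. This answers a question of Gaboriau from 2005.
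\end{abstract}

\maketitle

\section{Introduction}

Two countable groups are \emph{measure equivalent} if they admit commuting measure preserving actions on a non-zero $\sigma$-finite standard measure space, each with a fundamental domain of finite measure. Such a space is a \emph{coupling}, and the ratio of the measures of the two fundamental domains is its \emph{index}. The classification of groups up to this relation was proposed by M. Gromov. By work of D. Ornstein and B. Weiss (\cite{OW}), all infinite amenable groups are measure equivalent. On the other hand, D. Gaboriau showed in \cite{G02} that a coupling multiplies the $L^2$-Betti numbers by its index. N. Monod and Y. Shalom proved in \cite{MS} that couplings between direct products of negatively curved groups respect the factors, and C. Horbez and J. Huang classified a large family of right-angled Artin groups (RAAGs) in \cite{HH}.

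Let $I(\Lambda)$ be the set of indices of the ergodic couplings of $\Lambda$ with itself. It is $\{1\}$ if $\Lambda$ has a finite non-zero $L^2$-Betti number, and it is $\R_{>0}$ if $\Lambda$ has an infinite amenable direct factor. In \cite[Question 2.8]{G05} Gaboriau asked whether $I(\Lambda)$ can be discrete and different from $\{1\}$. To our knowledge no example has been found. In this paper we give one, and we solve the classification problem for finitely presented subgroups of direct products of free and surface groups. Both results come from the same rigidity property of subdirect products.

A \emph{Droms RAAG} is a RAAG whose finitely generated subgroups are again RAAGs. A \emph{limit group over a Droms RAAG} is a finitely generated group that is fully residually a Droms RAAG; the class contains all limit groups over free groups. M. Bridson, J. Howie, C. Miller and H. Short showed in \cite{BHMS09,BHMS13} that a finitely presented residually free group is a subdirect product of limit groups that is virtually the preimage of a subgroup of a nilpotent quotient. J. Lopez de Gamiz Zearra extended this to residually Droms RAAGs in \cite{L}.

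In \cite{KL} D. Kochloukova and J. Lopez de Gamiz Zearra, generalizing \cite{K}, proved that limit groups over Droms RAAGs are free-by-(torsion-free nilpotent). They used this to transfer homological questions about a subdirect product to a torsion-free nilpotent quotient. We apply the same strategy to measure equivalence, and we use their computation of $L^2$-Betti numbers to recognize the factors. One would expect an amenable quotient to be invisible to measure equivalence. It turns out that for subdirect products it carries almost all the information.

Let us describe the invariant. A finitely presented residually Droms RAAG $S$ has a subgroup of finite index $Z\times S_1$, where $Z$ is free abelian, $S_1$ is a subdirect product of centerless limit groups $\Gamma_1,\dots,\Gamma_n$ over Droms RAAGs, and
\[P=S_1/\big((S_1\cap\Gamma_1)\times\cdots\times(S_1\cap\Gamma_n)\big)\]
is torsion-free nilpotent (see Section \ref{sec:sub}). Let $\fp$ be the Lie algebra of the real Malcev completion of $P$, and let $\fk_i$ be the ideal that corresponds to the kernel of $P\to\Gamma_i/(S_1\cap\Gamma_i)$. We call $(\fp;\fk_1,\dots,\fk_n)$ the \emph{web} of $S$. Two webs are \emph{isomorphic} if they have the same $n$ and, after renumbering, there is an isomorphism of real Lie algebras that takes each $\fk_i$ to $\fk_i'$. Our first result is proved in Section \ref{sec:rigid}.

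\begin{theorem}\label{A}
Let $S$ and $S'$ be finitely presented residually Droms RAAGs, for instance finitely presented residually free groups. If $S$ and $S'$ are measure equivalent, then their webs are isomorphic, and their centers are both trivial or both non-trivial.
\end{theorem}

In particular, the web does not depend on the choices made. No integrability of the coupling is assumed. For comparison, T. Austin showed in \cite{Au} that integrable couplings between nilpotent groups preserve the associated graded Lie algebra.

In Section \ref{sec:converse} we prove the converse for free and surface factors. Surface groups are taken to be orientable.

\begin{theorem}\label{B}
Let $S$ and $S'$ be finitely presented subgroups of direct products of free groups and surface groups. Then $S$ and $S'$ are measure equivalent if and only if their webs are isomorphic and their centers are both trivial or both non-trivial.
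\end{theorem}

The earlier results known to us concern single factors (\cite{G05,BTW,CGMT}) and full direct products (\cite{MS}). We do not prove the converse of Theorem \ref{A} for arbitrary factors. Already for $n=1$ it contains the question, discussed in \cite{BTW}, of whether limit groups are measure equivalent to free groups, which we do not address.

\begin{corollary}\label{C}
(1) For $r\geq0$ let $K(r)$ be the kernel of a homomorphism $F_{r+2}^3\to\Z^r$ that is onto on each factor. Every finitely presented full subdirect product of three non-abelian free or surface groups is measure equivalent to $K(r)$ for exactly one $r$.\\[5pt]
(2) Among finitely presented residually Droms RAAGs, being of type $F_k$ is a measure equivalence invariant for every $k$.
\end{corollary}

In Section \ref{sec:index} an elementary abelian $p$-group takes over the role of the nilpotent quotient. This gives the answer to Gaboriau's question.

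\begin{theorem}\label{D}
For every prime $p$ there is a finitely generated subgroup $S$ of a direct product of three free groups such that
\[I(S)=\{p^j : j\in\Z\}.\]
\end{theorem}

\section{Preliminaries}

\subsection{Subdirect products}\label{sec:sub}

A subgroup of a direct product is \emph{subdirect} if it projects onto every factor and \emph{full} if it meets every factor non-trivially. An embedding $S<\Gamma_0\times\Gamma_1\times\cdots\times\Gamma_n$ as a subdirect product of limit groups over Droms RAAGs is \emph{neat} if $\Gamma_0$ is abelian, $S\cap\Gamma_0$ has finite index in $\Gamma_0$, and each $\Gamma_i$ with $i\geq1$ is centerless and meets $S$ non-trivially. In this case $S\cap\Gamma_0$ is the center of $S$.

\begin{theorem}[{\cite[Theorems 6.2 and 10.1]{L}}]\label{neat}
A finitely presented residually Droms RAAG $S$ has a neat embedding. For every neat embedding, the projection of $S$ to each pair of factors has finite index and each $\Gamma_i/(S\cap\Gamma_i)$ is virtually nilpotent.
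\end{theorem}

Put $Z=S\cap\Gamma_0$ and $L_i=S\cap\Gamma_i$ for $i\geq1$. Choose $\Gamma_i^*\supseteq L_i$ of finite index in $\Gamma_i$ with $\Gamma_i^*/L_i$ torsion-free nilpotent. Replace $S$ by $S\cap(Z\times\prod\Gamma_i^*)$ and each $\Gamma_i$ by the projection of this group. The new factors are still centerless, by Lemma \ref{creg} below. We call the result a \emph{reduced} subdirect product. It has the form $Z\times S_1$ with $S_1<\Gamma_1\times\cdots\times\Gamma_n$, and we write
\[N_i=\ker(S\to\Gamma_i),\qquad Q_i=\Gamma_i/L_i,\qquad P=S/(Z\times L_1\times\cdots\times L_n).\]
Then $P$ is a subdirect product of the torsion-free nilpotent groups $Q_i$, and $P\cap Q_i=1$. The kernel $K_i$ of $P\to Q_i$ is the image of $N_i$, and $K_iK_j$ has finite index in $P$ for $i\neq j$. The web is formed by the real Lie algebras of $P,K_1,\dots,K_n$. Objects attached to a second group $S'$ carry a prime.

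If $S$ is a finitely presented subgroup of a direct product of free and surface groups, then the $\Gamma_i$ can be taken to be free or surface groups. Indeed, replace the factors by the projections of $S$ and discard, one at a time, those that meet $S$ trivially. Then replace the product of the abelian factors by a free abelian quotient in which the center of $S$ embeds with finite index.

\subsection{Couplings and cocycles}

Let a countable group $\Lambda$ act on a standard probability space $(X,\mu)$, preserving the measure. We ignore null sets. A \emph{cocycle} into a locally compact group $R$ is a measurable map $c\colon\Lambda\times X\to R$ with $c(gh,x)=c(g,hx)c(h,x)$. Its \emph{conjugate} by a measurable map $f\colon X\to R$ is
\[c^f(g,x)=f(gx)c(g,x)f(x)^{-1}.\]
A \emph{coboundary} is a conjugate of the trivial cocycle. The group $\Lambda$ acts on $X\times R$ by $g(x,r)=(gx,c(g,x)r)$.

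Let $\Omega$ be a coupling of $\Lambda$ and $\Lambda'$. A fundamental domain $X$ for $\Lambda'$, rescaled to have measure $1$, identifies $\Omega$ with $X\times\Lambda'$ for some cocycle $c\colon\Lambda\times X\to\Lambda'$. Here $\Lambda'$ acts by right translations. Changing the fundamental domain conjugates $c$. The coupling is ergodic if and only if $X$ is ergodic. Measure equivalent groups have an ergodic coupling, and couplings can be composed (see \cite{F}).

For a normal subgroup $N$ of $\Lambda$ let $X_N$ be the space of ergodic components of $N$. If $c$ is trivial on $N$, then each $c(g,\cdot)$ is $N$-invariant, and $c$ descends to a cocycle of $\Lambda/N$ on $X_N$. If $M$ is another normal subgroup, then the conditional expectation on $X_M$ commutes with $\Lambda$. Hence
\begin{equation}\label{indep}
\mathbb{E}(u\mid X_M)=\mathbb{E}(u\mid X_{NM})\quad\text{for every bounded $N$-invariant function }u.
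\end{equation}

A measurable map $c\colon\Lambda\times X\to R$ is \emph{tight} on a subset $N\subseteq\Lambda$ if for every $\varepsilon>0$ there is a compact $C\subseteq R$ with $\mu\{x: c(g,x)\in C\}\geq1-\varepsilon$ for all $g\in N$. For cocycles, tightness is not affected by conjugation, and tightness on $N$ and on $M$ implies tightness on $NM$. The following lemma goes back to C. Moore and K. Schmidt (\cite{MSch}).

\begin{lemma}\label{tight}
Let $c\colon\Lambda\times X\to R$ be a cocycle.\\[3pt]
(1) Suppose that $R=\R$ or that $R$ is countable and torsion-free. If $L^2(X\times R)$ has a non-zero invariant vector, then $c$ is a coboundary over an invariant set of positive measure. If $c$ is tight, then it is a coboundary.\\[3pt]
(2) If $R$ is countable and abelian, $X$ is ergodic and $c$ is tight, then $c$ is a coboundary modulo a finite subgroup of $R$.
\end{lemma}

\begin{proof}
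A non-zero invariant vector gives an equivariant family of probability measures on $R$ over an invariant set of positive measure. If $R=\R$, take their lower medians. If $R$ is countable, take the finite sets of atoms of maximal mass. A torsion-free group acts freely on its non-empty finite subsets, so we obtain an equivariant choice of a point. In case (2) the finite sets are translates of a single one, and we factor out its stabilizer.

Now let $c$ be tight and let $U$ be an invariant set of positive measure. Take a compact neighborhood $C_0$ of the identity and a large compact set $C$. The inner products of $1_{U\times C}$ with the translates of $1_{U\times C_0}$ are bounded away from zero. Hence the vector of least norm in the closed convex hull of these translates is non-zero, invariant and supported over $U$. An exhaustion argument completes the proof.
\end{proof}

\subsection{Bounded cohomology}

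The next results are due to M. Burger, N. Monod and Y. Shalom; see \cite{BM} and \cite[Sections 3 and 4]{MS}.

\begin{theorem}\label{bc}
Let $\pi$ be a separable unitary representation of a countable group $\Lambda$.\\[3pt]
(1) If $N$ is normal in $\Lambda$, then the sequence
\[0\to H_b^2(\Lambda/N,\pi^N)\to H_b^2(\Lambda,\pi)\to H_b^2(N,\pi)\]
is exact.\\[3pt]
(2) If $\Lambda=A\times B$, then $H_b^2(\Lambda,\pi)\cong H_b^2(A,\pi^B)\oplus H_b^2(B,\pi^A)$.\\[3pt]
(3) If $c\colon\Lambda\times X\to\Lambda'$ comes from a coupling and $\pi'$ is a separable unitary representation of $\Lambda'$, then $H_b^2(\Lambda',\pi')$ embeds in $H_b^2(\Lambda,L^2(X,\pi'))$, where $\Lambda$ acts through $c$.
\end{theorem}

\begin{lemma}\label{creg}
Let $\Gamma$ be a non-trivial centerless limit group over a Droms RAAG. Then the subgroups of finite index in $\Gamma$ are centerless, and $H_b^2(\Gamma,\ell^2\Gamma)\neq0$.
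\end{lemma}

\begin{proof}
By \cite[Lemma 4.6]{KL}, a non-trivial limit group over a Droms RAAG is centerless if and only if its Euler characteristic is negative. This gives the first claim. By \cite[Theorem 1.3]{KL} and L\"uck's approximation theorem, the first $L^2$-Betti number of $\Gamma$ is $-\chi(\Gamma)>0$. Since $\Gamma$ is also finitely presented and maps onto $\Z$, it is acylindrically hyperbolic by \cite{Os}. Acylindrically hyperbolic groups satisfy $H_b^2(\Gamma,\ell^2\Gamma)\neq0$ by \cite{HO}.
\end{proof}

\section{Measure equivalence preserves the web}\label{sec:rigid}

\subsection{The factors}

We first adapt the argument of \cite{MS} from direct products to subdirect products.

\begin{proposition}\label{factors}
Let $S=Z\times S_1$, where $Z$ is finitely generated free abelian and $S_1$ is a full subdirect product of countable torsion-free groups $\Gamma_1,\dots,\Gamma_n$ with $H_b^2(\Gamma_i,\ell^2\Gamma_i)\neq0$. Let $S'=Z'\times S_1'$ be another such group. Let $c\colon S\times X\to S'$ be the cocycle of an ergodic coupling $\Omega$, and let $c_j$ be its coordinate in $\Gamma_j'$. Then $n=n'$, and $Z=1$ if and only if $Z'=1$. After renumbering, $c_i$ is a coboundary on $N_i=\ker(S\to\Gamma_i)$ for every $i$.
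\end{proposition}

\begin{proof}
Fix $j$ and let $\pi=L^2(X\times\Gamma_j')$. By parts (1) and (3) of Theorem \ref{bc}, $H_b^2(S,\pi)\neq0$. For each $i$, the groups $L_i=S\cap\Gamma_i$ and $N_i$ generate a normal subgroup $L_i\times N_i$ of $S$. If neither of them fixed a non-zero vector of $\pi$, then parts (1) and (2) would give $H_b^2(S,\pi)=0$. So, by Lemma \ref{tight}, $c_j$ is a coboundary on one of them over a set of positive measure. By normality the same holds over the $S$-translates of this set, and by ergodicity these cover $X$. Thus $c_j$ is a coboundary on $L_i$ or on $N_i$.

The group $L_i$ is infinite and normal in $\Gamma_i$, so $H_b^2(L_i,\ell^2\Gamma_i)\neq0$ by Theorem \ref{bc}(1). Hence $L_i$ is not amenable. Suppose that every $c_j$ is a coboundary on $L_i$. After conjugation, $X\times Z'$ is an $L_i$-invariant subset of $\Omega$, and F\o lner sets of $Z'$ give almost invariant probability measures on it. An equivariant map $\Omega\to L_i$ pushes them to almost invariant probability measures on $L_i$, a contradiction.

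Therefore there is $j=\sigma(i)$ such that $c_j$ is not a coboundary on $L_i$, and so it is a coboundary on $N_i$. Since $L_k\subseteq N_i$ for $k\neq i$, the map $\sigma$ is injective. By symmetry, $n=n'$.

Finally, $Z$ lies in every $N_i$. If $Z'=1$, then $c$ is tight on $Z$, and so $Z$ preserves a subset of $\Omega$ of finite positive measure. Since $Z$ has a fundamental domain, it is finite, and hence trivial. The converse follows by symmetry.
\end{proof}

\subsection{Cocycles of nilpotent groups}

In this subsection $P$ is a finitely generated nilpotent group acting on $X$, and $K_1,\dots,K_n$ are normal subgroups such that $K_iK_j$ has finite index for $i\neq j$.

\begin{definition}
A cocycle $\alpha\colon P\times X\to\R$ is \emph{linear} if there is an invariant measurable map $x\mapsto\psi_x\in\operatorname{Hom}(P,\R)$, called the \emph{slope}, such that $\alpha(g,x)-\psi_x(g)$ is tight.
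\end{definition}

The slope is the limit in measure of $\alpha(g^k,x)/k$. It follows that linearity can be checked on any equivariant quotient of $X$ on which $\alpha$ is defined. By dominated convergence, it can also be checked on ergodic components. For any map $\alpha\colon P\times X\to\R$ we write
\[\partial\alpha(g,x,y)=\alpha(g,x)-\alpha(g,y).\]

\begin{lemma}\label{square}
Let $X$ be ergodic and let $\alpha\colon P\times X\to\R$ be a measurable map such that $\partial\alpha$ is a linear cocycle on $X\times X$. Then there are maps $f\colon X\to\R$ and $m\colon P\to\R$ with $\alpha(g,x)=f(gx)-f(x)+m(g)$.
\end{lemma}

\begin{proof}
The slope of $\partial\alpha$ satisfies $\psi_{x,y}+\psi_{y,z}=\psi_{x,z}$, so $\psi_{x,y}=u(x)-u(y)$ for some measurable $u$. By invariance, $u(gx)-u(x)$ is constant in $x$. Translation by this constant preserves the distribution of $u$, so the constant is zero. Hence $u$ is constant and $\partial\alpha$ is tight.

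Subtract from each $\alpha(g,\cdot)$ a median. Then $\mu(|\alpha|>T)\leq2\mu^2(|\partial\alpha|>T)$ for every $T$, so $\alpha$ is tight. The expression $\alpha(gh,x)-\alpha(g,hx)-\alpha(h,x)$ does not depend on $x$, and by tightness it defines a bounded $2$-cocycle on $P$. As $P$ is amenable, it equals $m(gh)-m(g)-m(h)$ for a bounded function $m$. So $\alpha-m$ is a tight cocycle, and Lemma \ref{tight} applies.
\end{proof}

The next lemma is the source of the rigidity. Taking differences over relatively independent squares is a technique of B. Host and B. Kra (\cite{HK}).

\begin{lemma}\label{web}
Let $\alpha_1,\dots,\alpha_n\colon P\times X\to\R$ be cocycles such that $\alpha_i$ is tight on $K_i$ and $\alpha_1+\cdots+\alpha_n$ is tight. Then every $\alpha_i$ is linear.
\end{lemma}

\begin{proof}
We use induction on $n$, the case $n=1$ being trivial. By Lemma \ref{tight}, we can assume that $\alpha_i$ vanishes on $K_i$ and that $\sum\alpha_i$ is a coboundary. We can then assume that $X$ is ergodic.

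Let $Y$ be the relatively independent square of $X$ over $X_{K_n}$, with the diagonal action. On $Y$ we have $\partial\alpha_n=0$. So the inductive hypothesis shows that $\partial\alpha_i$ is linear on $Y$ for $i<n$.

Fix $i<n$ and put $P_0=K_iK_n$. This normal subgroup of finite index has finitely many ergodic components $X_1,\dots,X_r$, which are permuted transitively by $P$. By (\ref{indep}), the space $Y$ and the space $\bigsqcup_t X_t\times X_t$ induce the same probability measure on $X_{K_i}\times X_{K_i}$. The cocycle $\partial\alpha_i$ is defined on this quotient, so it is linear for $P_0$ on each $X_t\times X_t$. By Lemma \ref{square}, the restriction of $\alpha_i$ to $P_0\times X_t$ is conjugate to a homomorphism $m_t\colon P_0\to\R$.

Since $P$ is nilpotent, $m_t$ extends to $P$, and so it is invariant under conjugation by $P$. For $g\in P$ and $h\in P_0$ we have
\[\alpha_i(ghg^{-1},gx)=\alpha_i(g,hx)+\alpha_i(h,x)-\alpha_i(g,x).\]
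Hence $m_{gt}-m_t$ is bounded, and therefore zero. So all the $m_t$ equal a single homomorphism $m$. The cocycle $\alpha_i-m$ is tight on $P_0$, and hence on $P$. Thus $\alpha_i$ is linear for $i<n$, and then so is $\alpha_n$.
\end{proof}

\begin{proposition}\label{super}
Let $G_1,\dots,G_n$ be simply connected nilpotent Lie groups and let $H<G_1\times\cdots\times G_n$ be a closed connected subdirect product with $H\cap G_i=1$ for all $i$. Let $X$ be ergodic and let $c\colon P\times X\to H$ be a cocycle whose coordinate $c_i$ is tight on $K_i$ for every $i$. Then $c$ is conjugate, by a map into $H$, to a homomorphism $\rho\colon P\to H$. The $i$-th coordinate of $\rho$ is trivial on $K_i$.
\end{proposition}

\begin{proof}
Consider the products $A=A_1\times\cdots\times A_n$ of closed connected normal subgroups $A_i$ of $G_i$ such that, after conjugating $c$ in $H$,
\begin{equation}\label{const}
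c(g,y)^{-1}c(g,x)\in A\quad\text{for all $g$ and almost all }(x,y).
\end{equation}
The whole product has this property. Choose $A$ of minimal dimension and suppose that $A\neq1$. We use gothic letters for Lie algebras.

As $H\cap G_i=1$, the quotient $\fa/(\fa\cap\fh)$ is non-zero, and $\fh$ acts nilpotently on it. So there is a non-zero linear form on $\fa$ that vanishes on $\fa\cap\fh$ and on $[\fh,\fa]$. Since $H$ is subdirect, $[\fh,\fa]=\bigoplus[\mathfrak{g}_i,\fa_i]$. Hence the components of this form integrate to homomorphisms $\chi_i\colon A_i\to\R$ that are invariant under conjugation by $G_i$. They are not all trivial, and their sum vanishes on $A\cap H$. Put $\chi=(\chi_1,\dots,\chi_n)\colon A\to\R^n$ and let $W$ be the subspace $\chi(A\cap H)$.

Choose $s(g)\in H$ with $s(g)^{-1}c(g,x)\in A$ for almost all $x$, and define
\[\alpha(g,x)=\chi\big(s(g)^{-1}c(g,x)\big)\in W.\]
Its coordinates satisfy
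\[\partial\alpha_i(g,x,y)=\chi_i\big(c_i(g,y)^{-1}c_i(g,x)\big).\]
By the invariance of $\chi_i$, this is a cocycle on $X\times X$. It is tight on $K_i$, and $\sum_i\partial\alpha_i=0$. By Lemmas \ref{web} and \ref{square},
\[\alpha(g,x)=f(gx)-f(x)+m(g)\]
with $f$ and $m$ taking values in $\R^n$. Applying a linear projection onto $W$, we can assume that they take values in $W$. Conjugate $c$ by a measurable lift of $-f$ to $A\cap H$. Then $\alpha$ becomes independent of $x$, so (\ref{const}) holds for $\prod\ker\chi_i$. This contradicts minimality.

Thus $A=1$ and $c$ is conjugate to a homomorphism. The image of $K_i$ in $G_i$ is relatively compact by tightness, and so it is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
We can assume that $S$ and $S'$ are reduced. Let $c\colon S\times X\to S'$ be the cocycle of an ergodic coupling $\Omega$. By Lemma \ref{creg}, Proposition \ref{factors} applies. It gives the claim about the centers, and we can assume that $c_i$ is tight on $N_i$.

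Let $\bar c$ be the image of $c$ in $P'$. All coordinates of $\bar c$ are tight on $Z$, and all but the $i$-th are tight on $L_i$. Since $P'$ embeds in $\prod_{k\neq i}Q_k'$, the cocycle $\bar c$ is tight on $L_i$. Hence it is tight on $L=Z\times\prod L_i$. By Lemma \ref{tight}, after conjugation it descends to a cocycle $P\times X_L\to P'$, whose $i$-th coordinate is tight on $K_i$.

Let $H'$ be the real Malcev completion of $P'$, inside the product of those of the $Q_i'$. By Proposition \ref{super}, $\bar c$ is conjugate in $H'$ to a homomorphism. This homomorphism induces a map of Lie algebras $\rho\colon\fp\to\fp'$ with $\rho(\fk_i)\subseteq\fk_i'$.

We claim that $\rho$ is onto. Otherwise there is a non-trivial continuous homomorphism $\chi\colon H'\to\R$ such that $\chi(\bar c(s,x))=u(sx)-u(x)$ for some measurable $u$. View $\chi$ as a homomorphism on $S'$. The function $(x,s')\mapsto\chi(s')-u(x)$ on $\Omega$ is $S$-invariant, and $S'$ acts on it by translations by $\chi(S')\neq0$. It pushes the finite $S'$-invariant measure on $\Omega/S$ to a finite measure on $\R$ that is invariant under a non-zero translation. This is impossible.

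Therefore $\dim\fp\geq\dim\fp'$ and $\dim\fp/\fk_i\geq\dim\fp'/\fk_i'$ for all $i$. Exchanging $S$ and $S'$, we see that $\dim\fp=\dim\fp'$ and that the sums of the codimensions of the ideals agree. So $\rho$ is an isomorphism and $\rho(\fk_i)=\fk_i'$.
\end{proof}

\section{Subdirect products of free and surface groups}\label{sec:converse}

In this section we aim to prove Theorem \ref{B}. Let $\phi\colon\Gamma\to Q$ and $\phi'\colon\Gamma'\to Q'$ be epimorphisms and let $\Sigma$ be a coupling of $Q$ and $Q'$. We say that a coupling $\Omega$ of $\Gamma$ and $\Gamma'$ \emph{lies over} $\Sigma$ if there is an equivariant measurable map $\Omega\to\Sigma$ under which preimages of null sets are null.

We regard $Q$ as a coupling of $Q$ with itself. If a subgroup of finite index in $\Gamma$ maps onto $Q$, then $\Gamma$ is a coupling of the two groups that lies over $Q$. Composing with a coupling that lies over $Q$ preserves the property of lying over $\Sigma$.

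\begin{lemma}\label{tietze}
Let $\phi\colon F\to Q$ and $\phi'\colon F'\to Q'$ be epimorphisms from non-abelian free groups of finite rank, each of which kills an element of a basis. There are subgroups of finite index $E<F$ and $E'<F'$ that map onto $Q$ and $Q'$ and have the following properties.\\[3pt]
(1) If $Q=Q'$, there is an isomorphism $\theta\colon E\to E'$ with $\phi'\theta=\phi$.\\[3pt]
(2) If $\Sigma$ is a coupling of $Q$ and $Q'$ with a common fundamental domain, there is a coupling of $E$ and $E'$ that lies over $\Sigma$.
\end{lemma}

\begin{proof}
Let $r$ and $r'$ be the ranks. Let $E$ be the kernel of the map $F\to\Z/(2r'-2)$ that sends the distinguished basis element to $1$ and the other basis elements to $0$. These other $r-1$ elements belong to a basis of $E$, and their images generate $Q$. By Nielsen moves we can put the rest of this basis in $\ker\phi$. Define $E'$ symmetrically. Both groups have rank $2(r-1)(r'-1)+1\geq(r-1)+(r'-1)$. So they have bases
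\[x_1,\dots,x_a,y_1,\dots,y_b\qquad\text{and}\qquad x_1',\dots,x_a',y_1',\dots,y_b'\]
with $\phi(y_j)=1$ and $\phi'(x_j')=1$ for all $j$.

Let $D\subseteq\Sigma$ be a common fundamental domain. The groups $Q$ and $Q'$ act on $D$, and both action groupoids are identified with
\[\mathcal{Q}=\{(q,q',z): z\in D,\ (q,q')z\in D\}.\]
The groupoid $E\ltimes D$ is free on the arrows $(x_j,z)$ and $(y_j,z)$, and the latter are loops with trivial image in $\mathcal{Q}$. Let $\mathcal{F}$ be the free groupoid on the arrows $(x_j,z)$ and $(y_j',z)$, with its natural map to $\mathcal{Q}$.

Choose measurably a product $u(j,z)$ of $x$-arrows and their inverses with the same image in $\mathcal{Q}$ as $(y_j',z)$. Fixing the $x$-arrows and sending $(y_j',z)$ to $u(j,z)(y_j,z)$ defines an isomorphism $\mathcal{F}\to E\ltimes D$ over $\mathcal{Q}$. Symmetrically, $\mathcal{F}\cong E'\ltimes D$ over $\mathcal{Q}$.

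We obtain a cocycle $c\colon E\times D\to E'$ that lifts the cocycle of $\Sigma$ and such that each $c(\cdot,z)$ is bijective. Then $D\times E'$ is a coupling that lies over $\Sigma=D\times Q'$. This proves (2). For (1), take $\Sigma=Q$, so that $D$ is a point.
\end{proof}

\begin{lemma}\label{tofree}
Let $\Gamma$ be a non-abelian finitely generated free or surface group and let $\phi\colon\Gamma\to Q$ be an epimorphism onto a torsion-free nilpotent group. There are a free group $F$ of finite rank, an epimorphism $F\to Q$ that kills two elements of a basis, and a coupling of $\Gamma$ and $F$ that lies over $Q$.
\end{lemma}

\begin{proof}
The group $\Gamma$ maps onto every alternating group $A_k$. For $k\geq5$ the map $\Gamma\to Q\times A_k$ is onto, since the two factors have no common non-trivial quotient. Passing to the kernel of $\Gamma\to A_k$, we can assume that the rank or genus of $\Gamma$ is at least $h+2$, where $h$ is the Hirsch length of $Q$.

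Suppose that $\Gamma$ is free. If $Q\neq1$, then $Q$ maps onto $\Z$, and by Euclid's algorithm there is a basis in which all elements but the first have trivial image in $\Z$. Their images generate a subgroup of $Q$ of smaller Hirsch length. Repeating this at most $h$ times, we find a basis with two elements in $\ker\phi$.

Suppose that $\Gamma$ is a surface group. The mapping class group of a surface with one boundary component acts transitively on the primitive integral cohomology classes. So the same argument applies with handles instead of basis elements. It gives standard generators $a_1,b_1,\dots,a_g,b_g$ whose last two handles lie in $\ker\phi$. Write $\Gamma=E*_CE_1$, where $E$ is generated by the first $g-1$ handles, $E_1=\langle a_g,b_g\rangle$ and $C=\langle[a_g,b_g]\rangle$. Put $y=b_{g-1}$.

By \cite[Theorem 3.2]{G05}, $E_1$ has a free probability measure preserving action whose orbit relation splits as a free product $\mathcal{R}_C*\mathcal{S}$. Co-induce it to a free action of $\Gamma$ on a space $W$. The splitting lifts to $W$, and so $\mathcal{R}_\Gamma=\mathcal{R}_E*\mathcal{S}$. No non-trivial power of $y$ is conjugate into $E_1$, so $y$ acts ergodically on $W$. By \cite{G00}, subrelations of treeable relations are treeable and treeings realize the cost. Hence $\mathcal{S}$ has a treeing $(\tau_k)$ of cost $2-1=1$.

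Since $y$ is ergodic, we can compose each $\tau_k$ on both sides with partial isomorphisms of the orbit relation of $y$ so that the domains, and also the ranges, partition $W$. The new maps assemble into one transformation $T$. Together with a basis of $E$, it still forms a treeing of $\mathcal{R}_\Gamma$. So $F=E*\langle T\rangle$ acts freely with the same orbits as $\Gamma$. Moreover, $T$ moves points by elements of $\langle E_1,y\rangle\subseteq\ker\phi$. Hence the coupling given by this orbit equivalence lies over $Q$, where $F\to Q$ extends $\phi|_E$ and kills $T$. This map also kills $y$.
\end{proof}

\begin{proposition}\label{lift}
Let $\phi\colon\Gamma\to Q$ and $\phi'\colon\Gamma'\to Q'$ be as in Lemma \ref{tofree}, and let $\Sigma$ be an ergodic coupling of $Q$ and $Q'$. Then there is a coupling of $\Gamma$ and $\Gamma'$ that lies over $\Sigma$.
\end{proposition}

\begin{proof}
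By Lemma \ref{tofree}, we can assume that both groups are free and that both maps kill two basis elements. Using one of these elements, we lift the maps to epimorphisms onto $Q\times\Z$ and $Q'\times\Z$ that still kill a basis element.

The groups $\Z$ and $\lambda\Z$, acting on the closure of $\Z+\lambda\Z$ in $\R$, give ergodic self-couplings $\Theta$ of $\Z$ of every index. Choose $\Theta$ so that the ergodic coupling $\Sigma\times\Theta$ has index $1$. An ergodic coupling of index $1$ has a common fundamental domain. Indeed, its two fundamental domains can be written as $\bigsqcup X_k$ and $\bigsqcup g_kg_k'X_k$, where $X_k$ partitions the domain of the second group, and then $\bigsqcup g_k'X_k$ is a common one. Now apply Lemma \ref{tietze}(2) to $\Sigma\times\Theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
One implication is Theorem \ref{A}. For the other, we can assume that $S$ and $S'$ are reduced. Non-trivial finitely generated free abelian groups are measure equivalent, so we can also assume that $Z=Z'=1$.

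The isomorphism of webs realizes $P$ and $P'$ as cocompact lattices in the same Lie group $H$. It realizes $Q_i$ and $Q_i'$ as cocompact lattices in $G_i=H/\exp\fk_i$. Choose an ergodic $P$-invariant probability measure on the compact space $H/P'$ and lift it to a measure $\sigma$ on $H$. Also push it to $G_i/Q_i'$ and lift the result to a measure $\sigma_i$ on $G_i$. These measures are locally finite. So $(H,\sigma)$ is a coupling of $P$ and $P'$, and $(G_i,\sigma_i)$ is an ergodic coupling of $Q_i$ and $Q_i'$. The preimage in $H$ of a $\sigma_i$-null set is $\sigma$-null.

By Proposition \ref{lift}, there is a coupling $(\Omega_i,\nu_i)$ of $\Gamma_i$ and $\Gamma_i'$ that lies over $(G_i,\sigma_i)$. Disintegrate $\nu_i=\int\nu_{i,g}\,d\sigma_i(g)$; by uniqueness, the family $\nu_{i,g}$ is equivariant. Let $v_i(g)$ be the $\nu_{i,g}$-measure of a fundamental domain for $L_i$. This function is invariant, so it is a constant $v_i$. Its integral over a fundamental domain for $Q_i$ is the covolume of $\Gamma_i$ in $\Omega_i$, so $0<v_i<\infty$.

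Give $\Omega_1\times\cdots\times\Omega_n$ the measure
\[\nu=\int_H\nu_{1,h_1}\otimes\cdots\otimes\nu_{n,h_n}\,d\sigma(h),\]
where $h_i$ is the image of $h$ in $G_i$. It is invariant under $S\times S'$. Take a fundamental domain $D$ for $P$ in $H$, and over it take the product of fundamental domains for the $L_i$. This is a fundamental domain for $S$, of measure $\sigma(D)\,v_1\cdots v_n<\infty$. The same argument applies to $S'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
(1) If $n=3$, then $\fp=\fk_i\oplus\fk_j$ for $i\neq j$. Each ideal commutes with the other two, so $\fp$ is abelian. Moreover, $\fk_3$ is the graph of an isomorphism $\fk_1\to\fk_2$. Hence the web is determined by $r=\dim\fk_1$. The group $K(r)$ has this web, and it is finitely presented because it surjects on pairs (\cite[Theorem A]{BHMS13}). Now apply Theorem \ref{B}.

(2) Let $k\geq2$ and let $S$ be reduced. If $S$ is of type $F_k$, then by \cite[Theorem 1.1]{KL} its projection to any set of at most $k$ of the $\Gamma_i$ has finite index. The converse holds by the Virtual Surjection Theorem, proved in the recent preprint \cite[Theorem 1.3]{CS}. The condition on projections says that $\fp\to\bigoplus_{j\in J}\fp/\fk_j$ is onto whenever $|J|\leq k$, and this depends only on the web.
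\end{proof}

\begin{example}
For an integer $\lambda\geq2$ let $S_\lambda$ be the preimage of
\[\{(a,\,b,\,a+b,\,a+\lambda b): a,b\in\Z\}<\Z^4\]
under a product of four epimorphisms $F_2\to\Z$. Its web consists of four lines in the plane with cross-ratio $\lambda$. So the finitely presented groups $S_\lambda$ are pairwise not measure equivalent, although their nilpotent quotients $P$ are all isomorphic to $\Z^2$.
\end{example}

\section{On the indices of self-couplings}\label{sec:index}

\subsection{The group}

Fix a prime $p$. Let $R=F(u_1,u_2)\times F(u_3,u_4)$ act on the additive group $A=\mathbb{F}_p[t,t^{-1}]$, with every $u_k$ acting as multiplication by $t$. Put $Q=A\rtimes R$. Let $\Gamma$ be the free group on $u_1,\dots,u_4,y,z$. Let $\phi\colon\Gamma\to Q$ be the epimorphism that sends $u_k$ to $u_k$, sends $y$ to the constant polynomial $1\in A$, and kills $z$. Put $L=\ker\phi$ and $\Delta=\phi^{-1}(A)$. We define $S<\Gamma^3$ to be the preimage of
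\[P=\{(a_1r,\,a_2r,\,a_3r): a_i\in A,\ r\in R,\ a_1+a_2+a_3=0\}<Q^3.\]

This is a full subdirect product, and $L_i=S\cap\Gamma_i$ is a copy of $L$. Let $N_i$ be the kernel of the $i$-th projection and let $S_0=\ker(S\to R)$. For $i\neq j$, the $j$-th projection maps $N_i$ onto $\Delta$, and $N_iN_j=S_0$.

\begin{lemma}\label{fg}
The group $S$ is finitely generated.
\end{lemma}

\begin{proof}
The projection of $S$ to any pair of factors is the fibre product $\Gamma\times_R\Gamma$, which is finitely generated because $R$ is finitely presented. Choose a finitely generated subgroup $S_*$ of $S$ that maps onto all three of these projections. Then $S_*\cap L_3$ is normal in $\Gamma$. For $g,g'\in\Delta$, the group $S_*$ contains elements $(1,*,g)$ and $(*,1,g')$, and their commutator is $(1,1,[g,g'])$. So $S_*\cap L_3$ contains $[\Delta,\Delta]$.

The kernel $R_0$ of the action of $R$ on $A$ is finitely generated, by the elements $u_ku_l^{-1}$. Hence $A=\mathbb{F}_p[R/R_0]$ is a finitely presented $\Z R$-module. As $\Delta/[\Delta,\Delta]$ is a finitely generated $\Z R$-module, so is the kernel $L/[\Delta,\Delta]$ of its map onto $A$. After adding finitely many generators to $S_*$, we have $L_3\subseteq S_*$, and then $S_*=S$.
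\end{proof}

\begin{lemma}\label{lower}
Every integer power of $p$ lies in $I(S)$.
\end{lemma}

\begin{proof}
Let $j\geq0$. Multiplication by $(t-1)^j$ on $A$, extended by the identity on $R$, is an isomorphism $\psi$ from $Q$ onto a subgroup $Q'$ of index $p^j$. The element $z$ belongs to a basis of $\phi^{-1}(Q')$. Apply Lemma \ref{tietze}(1) to $\psi\phi\colon\Gamma\to Q'$ and $\phi\colon\phi^{-1}(Q')\to Q'$. We get an isomorphism $\theta\colon E\to E'$ between subgroups of finite index in $\Gamma$, with $\phi\theta=\psi\phi$, $\phi(E)=Q$ and $\phi(E')=Q'$. Being isomorphic, $E$ and $E'$ have the same index $d$ in $\Gamma$.

The map $\theta\times\theta\times\theta$ takes $S\cap E^3$ onto $S\cap(E')^3$. We have $[L:L\cap E]=d$, $[L:L\cap E']=d/p^j$ and $[P:P\cap(Q')^3]=p^{2j}$. Hence
\[[S:S\cap E^3]=d^3,\qquad [S:S\cap(E')^3]=p^{2j}(d/p^j)^3=d^3/p^j.\]
The quotient of $S\times S$ by the graph of this isomorphism is a transitive self-coupling of $S$. According to the order of the two actions, its index is $p^j$ or $p^{-j}$.
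\end{proof}

\subsection{The index of a cocycle}

We call a cocycle $c\colon\Lambda\times X\to\Lambda'$ between countable groups \emph{proper} if $\Lambda$ has a measurable fundamental domain $D$ in $X\times\Lambda'$, possibly of infinite measure. Let $D_x\subseteq\Lambda'$ be its fibre over $x$, and define
\[\iota(c)=\mathbb{E}\big(|D_x|\ \big|\ X_\Lambda\big).\]
This is an invariant function on $X$ with values in $(0,\infty]$, which records the covolume of $\Lambda$ over each ergodic component. It does not depend on $D$. It is unchanged by conjugating $c$ and by pulling $c$ back along an equivariant measure preserving map. If it is finite, then it is the index of the couplings over the ergodic components.

\begin{lemma}\label{mult}
Let $c\colon\Lambda\times X\to\Lambda'$ be proper, and let $N$ and $N'$ be normal subgroups of $\Lambda$ and $\Lambda'$ such that $c$ restricts to a cocycle $c|_N\colon N\times X\to N'$. If the induced cocycle $\bar c\colon\Lambda/N\times X_N\to\Lambda'/N'$ is proper, then
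\[\iota(c)=\iota(\bar c)\,\iota(c|_N).\]
\end{lemma}

\begin{proof}
Let $\bar D\subseteq X_N\times\Lambda'/N'$ and $E\subseteq X\times N'$ be fundamental domains for $\Lambda/N$ and $N$. Let $\tau$ be a section of $\Lambda'\to\Lambda'/N'$, and write $\bar x$ for the image of $x$ in $X_N$. For $g\in\Lambda$, the map
\[(x,n')\mapsto\big(gx,\ c(g,x)\,n'\,\tau(\bar c(g,\bar x))^{-1}\big)\]
normalizes the action of $N$ on $X\times N'$. So it takes $E$ to a fundamental domain $E'$ with $|E'_{gx}|=|E_x|$. Hence the function $\iota(c|_N)$ is $\Lambda$-invariant.

The set
\[D=\{(x,n'\tau(r)): (x,n')\in E,\ (\bar x,r)\in\bar D\}\]
is a fundamental domain for $\Lambda$, and $|D_x|=|E_x|\,|\bar D_{\bar x}|$. Take the conditional expectation first on $X_N$ and then on $X_\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
By Lemmas \ref{fg} and \ref{lower}, it remains to show that every ergodic self-coupling $\Omega$ of $S$ has index a power of $p$. Let $c=(c_1,c_2,c_3)\colon S\times X\to S$ be its cocycle. We use primes for the second copy of $S$ acting on $\Omega$. The proof has four steps.

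\smallskip
1) \emph{Normalization.} Permutations of the coordinates are automorphisms of $S$. So, by Proposition \ref{factors}, we can assume that $c_i$ is tight on $N_i$. The image of $c$ in $R$ is a quotient of every $c_i$, so it is tight on $N_1N_2=S_0$. By Lemma \ref{tight}, we can assume that it is trivial on $S_0$. It then descends to a cocycle $\bar c\colon R\times X_{S_0}\to R$.

Now $c_i$ takes values in $\Delta$ on $N_i$, so it is a coboundary in $\Delta$ there. Conjugating $c$ by a map into $S_0$, we make $c_1$ trivial on $N_1$. Conjugating next by a map into $N_1$, we make $c_2$ trivial on $N_2$. Finally, choose $f\colon X\to\Delta$ such that $c_3^f$ is trivial on $N_3$. The cocycles $c_1$, $c_2$ and $c_3^f$ descend to cocycles
\[d_i\colon\Gamma\times X_{N_i}\to\Gamma.\]
Each $d_i$ maps $\Delta$ into $\Delta$ and induces $\bar c$. Also, $c$ maps $N_1$ into $N_1$, and it maps $L_3=N_1\cap N_2$ into $L_3$.

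\smallskip
2) \emph{The cocycles $d_i$ and $\bar c$ are proper.} Exchange the two copies of $S$ in the first paragraph of Step 1. We obtain $S$-equivariant maps $\Psi\colon\Omega\to S/S_0$ and $\Psi_i\colon\Omega\to S/N_i$, where $\Psi$ is $S_0'$-invariant and $\Psi_i$ is $N_j'$-invariant for some $j$ depending on $i$.

Suppose that $j\neq i$. On $L_i$ the cocycle $c$ is tight modulo $L_i'$, and $S'/L_i'$ is torsion-free. So some conjugate of $c$ maps $L_i$ into $L_i'\subseteq N_j'$. In the corresponding coordinates on $\Omega$, the map $x\mapsto\Psi_i(x,1)$ is $L_i$-equivariant. It gives an $L$-invariant probability measure on $\Gamma$, which is impossible.

Hence $\Psi_i$ is invariant under $N_i\times N_i'$, and it descends to a $\Gamma$-equivariant map $X_{N_i}\times\Gamma\to\Gamma$. The preimage of the identity is a fundamental domain, so $d_i$ is proper. In the same way, $\Psi$ shows that $\bar c$ is proper.

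\smallskip
3) \emph{Reduction to $L_3$.} The second projection identifies $N_1/L_3$ with $\Delta$, and the cocycle induced on this quotient is a pull-back of $d_2|_\Delta$. So Lemma \ref{mult} gives
\[\iota(c)=\iota(d_1)\,\iota(d_2|_\Delta)\,\iota(c|_{L_3}),\qquad \iota(d_i)=\iota(\bar c)\,\iota(d_i|_\Delta).\]
Each $\iota(d_i)$ is finite. Indeed, Lemma \ref{mult}, applied to $N_i$ and to a conjugate of $c$ whose $i$-th coordinate is $d_i$, exhibits it as a factor of $\iota(c)$. Hence $\iota(\bar c)$ is finite too.

Thus $d_i$ and $\bar c$ define self-couplings of $\Gamma$ and of $R$. The first $L^2$-Betti number of $\Gamma$ is $5$ and the second $L^2$-Betti number of $R$ is $1$. By \cite{G02}, these couplings have index $1$. Therefore
\begin{equation}\label{red}
\iota(d_3|_\Delta)=1\qquad\text{and}\qquad\iota(c|_{L_3})=\iota(c)
\end{equation}
almost everywhere.

\smallskip
4) \emph{Rigidity of $A$.} From now on we work on a generic ergodic component $X_0$ of $S_0$. Its quotient $Y$ by $N_3$ is an ergodic $\Delta$-space. Let $\alpha_1,\alpha_2,\alpha_3\colon S_0\times X_0\to A$ be the images under $\phi$ of $c_1$, $c_2$ and $c_3^f$. Then $\alpha_i$ vanishes on $N_i$, and $\alpha_1+\alpha_2+\alpha_3$ is a coboundary.

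In particular, $\alpha_2+\alpha_3$ is tight on $N_1$. Since $N_2N_3=S_0$, equation (\ref{indep}) shows that $\alpha_2(s,\cdot)$ and $\alpha_3(s,\cdot)$ are independent random variables. It follows that the difference of two independent copies of $\alpha_3(s,\cdot)$ is tight as $s$ ranges over $N_1$. As $N_1$ projects onto $\Delta$, the same holds for all $s\in\Delta$, where we now view $\alpha_3$ as the cocycle $\phi\circ d_3|_\Delta$ on $Y$.

Choose a finite set $C\subseteq A$ that contains each of these differences with probability greater than $1/2$. Then choose $m(s)\in A$ such that $\alpha_3(s,\cdot)-m(s)$ lies in $C$ with probability greater than $1/2$. For any finite set $C'$, the probability that $\alpha_3(s,\cdot)-m(s)\notin C'+C$ is at most twice the probability that the difference is not in $C'$. So $\alpha_3-m$ is tight.

By the cocycle identity, $m(ss')-m(s)-m(s')$ takes finitely many values. They generate a finite subgroup $B$ of $A$, and $m$ induces a homomorphism $\rho\colon\Delta\to A/B$. By Lemma \ref{tight}(2), after enlarging $B$, the cocycle $\alpha_3$ modulo $B$ is conjugate to $\rho$. Since $\alpha_1$ and $\alpha_2$ vanish on $L_3$, the cocycle $\alpha_3$ is tight on $L$, and so $\rho(L)$ is finite. Enlarging $B$ again, we can assume that $\rho(L)=0$. Modify $f$, and with it $d_3|_\Delta$, by a map $Y\to\Delta$ so that $\alpha_3=\rho$ modulo $B$.

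Put
\[M=\phi^{-1}(B),\qquad M_0=\ker\rho,\qquad q=[A/B:\rho(\Delta)],\qquad k=[M_0:L].\]
The cocycle $d_3$ maps $M_0$ into $M$. On $\Delta/M_0$ it induces the injective homomorphism $\rho$, which is a proper cocycle of index $q$. By Lemma \ref{mult} and (\ref{red}), $q$ is finite and $M_0$ has covolume $1/q$ in $Y\times M$. Hence $L$ has covolume $k/q$ in $Y\times M$, and also in $X_0\times M$.

We compute this covolume in a second way. On $L_3$, both $c_3$ and $c_3^f$ take values in the normal subgroup $M$ of $\Delta$. So the class of $f$ modulo $M$ is $L_3$-invariant. On each ergodic component of $L_3$, the two cocycles therefore differ by a conjugation in $M$ and an automorphism of $M$, and they give the same covolume. Since $c_3$ maps $L_3$ into $L$ and $[M:L]=|B|$, this covolume is $|B|\,\iota(c|_{L_3})$. By (\ref{red}), $k$ is finite and
\[\iota(c)=\frac{k}{q\,|B|}.\]
The numbers $k$, $q$ and $|B|$ are orders of finite subquotients of $A$, so they are powers of $p$.
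\end{proof}

\begin{thebibliography}{99}

\bibitem{Au} T. Austin, \emph{Integrable measure equivalence for groups of polynomial growth}, Groups Geom. Dyn. 10 (2016).

\bibitem{BHMS09} M. R. Bridson, J. Howie, C. F. Miller III, H. Short, \emph{Subgroups of direct products of limit groups}, Ann. of Math. 170 (2009).

\bibitem{BHMS13} M. R. Bridson, J. Howie, C. F. Miller III, H. Short, \emph{On the finite presentation of subdirect products and the nature of residually free groups}, Amer. J. Math. 135 (2013).

\bibitem{BTW} M. R. Bridson, M. Tweedale, H. Wilton, \emph{Limit groups, positive-genus towers and measure-equivalence}, Ergodic Theory Dynam. Systems 27 (2007).

\bibitem{BM} M. Burger, N. Monod, \emph{Continuous bounded cohomology and applications to rigidity theory}, Geom. Funct. Anal. 12 (2002).

\bibitem{CS} T. Cohen, M. Shusterman, \emph{Virtual surjection and the $n$-$(n+1)$-$(n+2)$ theorem for discrete groups}, arXiv:2607.18079.

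\bibitem{CGMT} C. Conley, D. Gaboriau, A. Marks, R. Tucker-Drob, \emph{One-ended spanning subforests and treeability of groups}, arXiv:2104.07431.

\bibitem{F} A. Furman, \emph{Gromov's measure equivalence and rigidity of higher rank lattices}, Ann. of Math. 150 (1999).

\bibitem{G00} D. Gaboriau, \emph{Co\^ut des relations d'\'equivalence et des groupes}, Invent. Math. 139 (2000).

\bibitem{G02} D. Gaboriau, \emph{Invariants $\ell^2$ de relations d'\'equivalence et de groupes}, Publ. Math. IH\'ES 95 (2002).

\bibitem{G05} D. Gaboriau, \emph{Examples of groups that are measure equivalent to the free group}, Ergodic Theory Dynam. Systems 25 (2005).

\bibitem{HH} C. Horbez, J. Huang, \emph{Measure equivalence classification of transvection-free right-angled Artin groups}, J. \'Ec. polytech. Math. 9 (2022).

\bibitem{HK} B. Host, B. Kra, \emph{Nonconventional ergodic averages and nilmanifolds}, Ann. of Math. 161 (2005).

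\bibitem{HO} M. Hull, D. Osin, \emph{Induced quasicocycles on groups with hyperbolically embedded subgroups}, Algebr. Geom. Topol. 13 (2013).

\bibitem{K} D. H. Kochloukova, \emph{On subdirect products of type $FP_m$ of limit groups}, J. Group Theory 13 (2010).

\bibitem{KL} D. H. Kochloukova, J. Lopez de Gamiz Zearra, \emph{On subdirect products of type $FP_n$ of limit groups over Droms RAAGs}, arXiv, 2021.

\bibitem{L} J. Lopez de Gamiz Zearra, \emph{Subgroups of direct products of limit groups over Droms RAAGs}. Theorem numbers are as quoted in \cite{KL}.

\bibitem{MS} N. Monod, Y. Shalom, \emph{Orbit equivalence rigidity and bounded cohomology}, Ann. of Math. 164 (2006).

\bibitem{MSch} C. C. Moore, K. Schmidt, \emph{Coboundaries and homomorphisms for non-singular actions and a problem of H. Helson}, Proc. London Math. Soc. 40 (1980).

\bibitem{OW} D. Ornstein, B. Weiss, \emph{Ergodic theory of amenable group actions I: the Rohlin lemma}, Bull. Amer. Math. Soc. 2 (1980).

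\bibitem{Os} D. Osin, \emph{On acylindrical hyperbolicity of groups with positive first $\ell^2$-Betti number}, Bull. Lond. Math. Soc. 47 (2015).

\end{thebibliography}

\end{document}
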